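\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\cS{\mathcal S}\def\cP{\mathcal P}\def\cF{\mathcal F}
\def\cD{\mathcal D}\def\cR{\mathcal R}\def\cK{\mathcal K}
\def\cB{\mathcal B}\def\cA{\mathcal A}\def\cT{\mathcal T}
\def\cZ{\mathcal Z}\def\cJ{\mathcal J}\def\cU{\mathcal U}
\def\eps{\varepsilon}\def\la{\lambda}\def\Om{\Omega}
\def\id{\mathrm{id}}\def\dist{\mathrm{dist}}

\begin{document}

\title[Dimension for random countable analytic IFS]{The dimension of invariant measures for random countable analytic iterated function systems with overlaps}
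\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mihailescu and Urba\'nski proved that the projections of an ergodic measure by a random countable conformal iterated function system are exact dimensional, and expressed their dimension through a projectional entropy. We compute this entropy for non-linear analytic systems on an interval. The dimension is either $0$ or $\min\{1,h/\chi\}$, where $\chi$ is the Lyapunov exponent and $h$ is the entropy rate of the composed maps. This holds for every ergodic measure if the maps are M\"obius or doubly exponentially separated, and for arbitrary analytic maps if the digits are independent given the environment. The environment is any ergodic system, and the maps depend on it only measurably. Thus the exact overlaps conjecture is true for these random systems. We show that it is false for random self-similar systems, so non-linearity cannot be dropped. As an application we find the dimension of continued fractions with stationary real partial quotients.
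\end{abstract}

\maketitle

\section{Introduction}

A probability measure $\nu$ on the line is \textit{exact dimensional} when the limit
$$\lim_{r\to0}\frac{\log\nu(B(x,r))}{\log r}$$
exists and has the same value $\delta$ at $\nu$-almost all points. Its Hausdorff and packing dimensions are then equal to $\delta$. After the work of Young \cite{Yo} and of Barreira, Pesin and Schmeling \cite{BPS} on hyperbolic measures, Feng and Hu \cite{FH} established this property for projections of ergodic measures by finite conformal iterated function systems (IFS) with arbitrary overlaps. Mihailescu and Urba\'nski \cite{MU} extended it to countable alphabets and to maps chosen by an ergodic environment. They proved that $\delta=h_\mu(\cS)/\chi$, where $h_\mu(\cS)$ is the random projectional entropy of the invariant measure $\mu$ and $\chi$ is its Lyapunov exponent.

This formula does not evaluate $\delta$, because $h_\mu(\cS)$ is defined by conditioning on the limit point. In \cite{MU} it is estimated from above, and also from below when the number of overlaps is bounded. The value one hopes for is
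\begin{equation}\label{formula}
\delta=\min\{1,h/\chi\},
\end{equation}
where $h$ is the rate at which the composition of the first $n$ maps gains entropy, given the environment. If different words give different maps, then $h$ is the entropy of $\mu$ relative to the environment, and \eqref{formula} is the \textit{exact overlaps conjecture}.

For typical members of transversal families, \eqref{formula} goes back to \cite{SSU} and earlier work. Under exponential separation it was proved by Hochman \cite{Ho} for self-similar measures, by Hochman and Solomyak \cite{HS} for M\"obius maps, and by Rapaport \cite{Ra} for analytic maps; see \cite{FR} for the plane. Jordan and Rapaport \cite{JR} treated all ergodic measures on exponentially separated self-similar systems. The separation assumption was recently removed for self-similar measures by Kittle and Kogler \cite{KK} and by OpenAI \cite{O1}, with arguments that rest on the commutativity of addition. The results of \cite{Ho,HS,Ra,FR,JR,KK,O1} concern finitely many maps and no environment, and all but \cite{JR} concern independent digits.

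\medskip

Our \textbf{main results} are set in the framework of \cite{MU}, for analytic maps of an interval. The alphabet is countable, the environment is an arbitrary ergodic system, and $\mu$ is an ergodic measure with finite relative entropy and finite exponent. We assume that the system is \textit{non-linear} for $\mu$ (Definition \ref{defs}), and that the past digits do not determine the limit point, which is equivalent to $\delta>0$. In Theorem \ref{main} we prove \eqref{formula}, that is $h_\mu(\cS)=\min\{\chi,h\}$, in each of the following cases:
\begin{enumerate}[(i)]
\item the maps are M\"obius, and $\mu$ is \textit{arbitrary};
\item distinct compositions of length $n$ are at distance at least $2^{-2^{Bn}}$, and $\mu$ is \textit{arbitrary};
\item the maps are \textit{arbitrary} analytic contractions, and the digits are independent given the environment.
\end{enumerate}
There is no separation assumption in (i) and (iii), and exact overlaps are allowed throughout. In Section \ref{classes} we apply the theorem to continued fractions with stationary real partial quotients, and to an open class of systems for which it covers all invariant measures.

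Random systems \textbf{behave differently} from deterministic ones here. Proposition \ref{counter} gives a random self-similar system with two maps, no exact overlaps and arbitrarily small dimension, where \eqref{formula} predicts $1/2$. The environment makes the tiny differences between many words appear at the same few scales, where they cancel. So the theorem of \cite{KK,O1} has no analogue over a general environment, and a positive result has to use non-linearity.

In the proof we reveal all the digits except those in a sparse periodic family of long blocks. If $\delta<1$, the limit point then has entropy at most $\delta\chi$ per hidden digit (Section \ref{upper}). This part follows the scheme of \cite{Ho}. On the other hand, we show that the limit point determines the maps of most hidden blocks (Section \ref{recover}). Suppose two choices of these blocks give the same point and the same derivative. Then a revealed word lying between them is either partly predictable from its past, or partly predictable from its future, and neither can happen often. The revealed words play the part of the random multipliers of Peres, Simon and Solomyak \cite{PSS}. The non-linearity we need is a measurable form of Dolgopyat's non-integrability condition \cite{Do}, expressed through the dual system of \cite{BKT}.

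This argument needs a bound on the number of zeros of a difference of two compositions. In case (iii) we obtain one in Section \ref{nonproj} from a spectral gap in the style of Kesten \cite{Ke}. The gap comes from a continuous version of the recursive Hilbert ball colouring which OpenAI introduced to prove that Thompson's group $F$ is not amenable \cite{O2}. We combine it with the construction of flows in non-discrete pseudogroups, which goes back to Nakai \cite{Na} and Rebelo \cite{Re}.

We do not settle the case in which both the analytic maps and the measure are arbitrary, and we do not treat higher dimensions.

\section{Random countable analytic IFS with overlaps, and their entropies.}

Let $I=[0,1]$, and let $\Om_t$ be the open $t$-neighbourhood of $I$ in $\mathbb C$. Fix $0<\varrho<1$ and $c_0>0$, and put $\Om=\Om_\varrho$ and $\|v\|=\sup_I|v|$. Logarithms are in base $2$. The letters $C,c$ denote positive constants which may change from line to line.

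\begin{defin}
A \textit{random countable analytic IFS} $\cS$ consists of an invertible ergodic transformation $\theta$ of a Lebesgue probability space $\Lambda$, a countable alphabet $E$, and maps $\varphi_e^\la:I\to I$ depending measurably on $\la\in\Lambda$. Each map extends to a univalent map of $\Om_{3\varrho}$ whose derivative has modulus at most $2^{-c_0}$.
\end{defin}

Every composition $F$ of these maps is univalent on $\Om_{3\varrho}$. Put $r(F)=|F'(0)|$. By Koebe's theorem, on $\Om_{2\varrho}$ we have
\begin{equation}\label{koebe}
|F''/F'|+|(F''/F')'|\le C,\qquad |F(z)-F(w)|\asymp r(F)|z-w|,
\end{equation}
and $F(\Om_{2\varrho})$ contains the $c\,r(F)$-neighbourhood of $F(\Om)$.

Let $\mu$ be an ergodic $\theta\times\sigma$-invariant probability on $\Lambda\times E^{\N}$ whose marginal is the given measure on $\Lambda$. Let $\PP$ be its natural extension to pairs $(\la,(e_i)_{i\in\Z})$. We write $e_a^b=(e_a,\dots,e_b)$ and
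$$f_i=\varphi_{e_i}^{\theta^{i-1}\la},\qquad F_{a,b}=f_{a+1}\circ\dots\circ f_b,\qquad X_a=\lim_{b\to\infty}F_{a,b}(0).$$
The \textit{past} $\cP_a$ is generated by $\la$ and the digits $e_i$ with $i\le a$. The \textit{future} $\cF_a$ is generated by $\la$ and the digits with $i>a$. A finite word, or its composition, is \textit{admissible} if it has positive probability given $\la$. We assume throughout that
$$H_1:=H(e_1\mid\la)<\infty,\qquad \chi:=-\EE\log|f_1'(X_1)|<\infty .$$
Then $t_n:=\lfloor-\log r(F_{0,n})\rfloor$ satisfies $t_n/n\to\chi$ almost surely and in $L^1$.

\begin{thm}[\cite{MU}]\label{mu}
For almost every $\la$, the law $\nu_\la$ of $X_0$ given $\la$ is exact dimensional, with dimension $\delta=h_\mu(\cS)/\chi$. Here $h_\mu(\cS)=H(e_1\mid\la,X_1)-H(e_1\mid\la,X_0)$.
\end{thm}

Let $\bar h=H(e_1\mid\cP_0)=\lim\frac1nH(e_1^n\mid\la)$ be the relative entropy of $\mu$, and put
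$$h=\lim_{n\to\infty}\frac1nH(F_{0,n}\mid\la)=\inf_n\frac1nH(F_{0,n}\mid\la).$$
We have $h=\bar h$ if there are \textit{no exact overlaps}, that is, if for almost every $\la$ different admissible words of equal length give different maps. By \eqref{koebe}, the limit $B_b=\lim_{a\to-\infty}F_{a,b}''/F_{a,b}'$ exists on $\Om_{2\varrho}$. The numbers $\beta_b=B_b(X_b)$ satisfy
\begin{equation}\label{dual}
\beta_b=\psi_b(\beta_{b-1}),\qquad \psi_b(y)=f_b'(X_b)\,y+(f_b''/f_b')(X_b).
\end{equation}

\begin{defin}\label{defs}
(a) $\cS$ is \textit{non-linear} for $\mu$ if $\beta_0$ is not $\cF_0$-measurable.

(b) $\cS$ is \textit{projective} if for almost every $\la$ there is a univalent map $\mathsf h$ on $\Om_{3\varrho}$ with the following property. For any two admissible compositions $F,\tilde F$ over the same interval $[0,n]$, the map $\mathsf h\circ\tilde F$ is a M\"obius image of $\mathsf h\circ F$. Systems of M\"obius maps are projective.

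(c) $\mu$ is a \textit{random Bernoulli measure} if the digits are independent given $\la$.
\end{defin}

We begin with two lemmas on differences of analytic maps.

\begin{lem}\label{zeros}
Let $v$ be holomorphic on $\Om$, with $|v|\le1$ and $\|v\|\ge2^{-\ell}$, $\ell\ge1$. Then $v$ has at most $C\ell$ zeros $z_j$ in $\Om_{\varrho/2}$, and $v=e^{g}\prod(z-z_j)$ with $|\mathrm{Re}\,g|+|g'|\le C\ell$ on $\Om_{\varrho/4}$. Moreover $\sup_J|v|\ge(|J|/2)^{C\ell}$ for every interval $J\subset I$.
\end{lem}

\begin{proof}
Jensen's inequality bounds the number of zeros. The maximum principle on $\Om_{3\varrho/4}$ gives $\mathrm{Re}\,g\le C\ell$ on $\Om_{\varrho/2}$, and $\mathrm{Re}\,g\ge-C\ell$ at some point of $I$. Now apply Harnack's inequality. For the last assertion, average $\log|v|$ over $J$.
\end{proof}

For two compositions put $\rho(F,\tilde F)=\|\tilde F-F\|/\max\{r(F),r(\tilde F)\}$.

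\begin{lem}\label{pairs}
Let $F,\tilde F,g,\tilde g,s$ be compositions. Let $\Delta=\tilde F-F$, and let $\cZ$ be its set of zeros in $\Om_{\varrho/2}$.

(a) Suppose $\rho(F,\tilde F)\ge2^{-\ell}$, $\ell\ge1$. Then $\#\cZ\le C\ell$. If $x\in I$ and $\dist(x,\cZ)\ge u$, where $u\le1/2$, then
$$|\Delta'(x)/\Delta(x)|\le C\ell/u,\qquad|\Delta(x)|\ge u^{C\ell}r(F).$$
If $\cS$ is projective and $F,\tilde F$ are admissible over the same interval, the bounds on $\#\cZ$ and $\Delta'/\Delta$ hold with $1$ in place of $\ell$.

(b) We have $\rho(F,\tilde F)\ge c\,r(s)\rho(Fs,\tilde Fs)$. If $\rho(F,\tilde F)\ge2^{-\ell}$, $\ell\ge1$, then $\rho(Fs,\tilde Fs)\ge(r(s)/2)^{C\ell}$.

(c) We have $\max\{\rho(F,\tilde F),\rho(Fg,\tilde F\tilde g)\}\ge c\|g-\tilde g\|$.
\end{lem}

\begin{proof}
By \eqref{koebe}, $\sup_\Om|\Delta|\le\|\Delta\|+C\max\{r(F),r(\tilde F)\}$. Lemma \ref{zeros}, applied to $\Delta/\sup_\Om|\Delta|$, gives the general part of (a) and the second part of (b). The first part of (b) follows from $\|\Delta\circ s\|\le\|\Delta\|$.

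In the projective case put $G=\mathsf h\circ F$. Then $\mathsf h\tilde F-\mathsf hF=Q_2(G)/Q_1(G)$, where $Q_i$ is a polynomial of degree at most $i$ and $Q_1(G)$ has no zeros. The quotient $\Delta/(\mathsf h\tilde F-\mathsf hF)$ is comparable to a constant on $\Om$, so its logarithmic derivative is bounded on $I$. By Koebe's theorem, $|G'(x)/(G(x)-w)|\le C/u$ if the univalent map $G$ omits $w$ on $B(x,\varrho u/2)$. This completes (a).

For (c), use $\|Fg-\tilde F\tilde g\|\ge c\,r(F)\|g-\tilde g\|-\|\Delta\|$, and note that $r(\tilde F)\asymp r(F)$ when $\rho(F,\tilde F)$ is small.
\end{proof}

Let $\cD_t(x)$ be the dyadic interval of length $2^{-t}$ containing $x$. For a measure $\zeta$, write $H(\zeta;t)$ for its entropy on these intervals, and $H(\zeta;t'|t)=H(\zeta;t')-H(\zeta;t)$. The last quantity is concave in $\zeta$. Moving points by $O(2^{-t})$ changes $H(\zeta;t)$ by $O(1)$, and a map of bounded distortion only shifts the scale, up to an error $O(1)$. Let $\zeta_a$ be the law of $X_a$ given $\cP_a$.

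\begin{lem}\label{entdim}
(a) $H(\zeta_0;m)/m\to\delta$ in $L^1$.

(b) $\displaystyle\lim_{m_0\to\infty}\limsup_{m\to\infty}\EE\,\frac1m\sum_{t<m}\Big|\frac{H(\zeta_0;t+m_0|t)}{m_0}-\delta\Big|=0$.
\end{lem}

\begin{proof}
(a) By Theorem \ref{mu}, $-\frac1m\log\nu_\la(\cD_m(X_0))\to\delta$ in $L^1$. Given $\la$, the mutual information of $\cP_0$ and $e_1^n$ is $H(e_1^n\mid\la)-n\bar h=o(n)$. Since $Cm$ digits determine $\cD_m(X_0)$ up to $O(1)$ choices, the mutual information of $\cP_0$ and $\cD_m(X_0)$ is $o(m)$. So $\nu_\la$ may be replaced by $\zeta_0$. Now take expectations given $\cP_0$.

(b) For $1\le t<m$ let $\tau\le Cm$ be the first time with $t_\tau\ge t$. Conditioning on $\cP_\tau$ gives
$$H(\zeta_0;t+m_0|t)\ge\EE\big[H(\zeta_\tau;m_0)-\min\{m_0,t_\tau-t\}\ \big|\ \cP_0\big]-C .$$
Put $w_i=C-\log r(f_i)$, which is integrable. We have $\tau=i$ for at most $w_i$ values of $t$, and then $t_\tau-t\le w_i$. Hence
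$$\EE\sum_{t<m}\big(\delta m_0-H(\zeta_0;t+m_0|t)\big)_+\le Cm\,\EE\Big[w_0\big((\delta m_0-H(\zeta_0;m_0))_++\min\{m_0,w_0\}+C\big)\Big].$$
The last expectation is $o(m_0)$ by (a) and dominated convergence. Finally $\sum_{t<m}H(\zeta_0;t+m_0|t)=m_0H(\zeta_0;m)+O(m_0^2)$, so (a) controls the positive deviations as well.
\end{proof}

It follows that
\begin{equation}\label{total}
H\big(t_n,\cD_{t_n}(X_0)\mid\cP_0\big)=\delta\chi n+o(n),
\end{equation}
and the same holds given $\la$ alone. As $F_{0,n}$ determines this pair up to $O(1)$ choices, we get $\delta\le\min\{1,h/\chi\}$.

\begin{lem}\label{spread}
Put $c_1=c_0/5$.

(a) Suppose $X_0$ is not $\cP_0$-measurable. There are $c>0$ and events $T_m\in\cP_m$ with $\PP(T_m)\to1$ such that for large $m$, almost surely, for all $z\in\R$,
$$\PP\big(T_m\cap\{|F_{0,m}(0)-z|\le2^{-c_1m}\}\mid\cP_0\big)\le2^{-cm}.$$

(b) If $\cS$ is non-linear, the same holds for $(F''_{-m,0}/F'_{-m,0})(X_0)$, conditionally on $\cF_0$, with events $T^*_m\in\cF_{-m}$.
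\end{lem}

\begin{proof}
(a) Choose $\kappa>0$, and $j$ with $2^{-c_0j}\le\kappa$, such that the following event $A\in\cP_0$ has positive probability: $\PP(|F_{0,j}(0)-y|>2\kappa\mid\cP_0)\ge\kappa$ for every $y$. Let $n=\lfloor c_1m/(4\chi)\rfloor$. Let $T_m$ be the event that $r(F_{0,n})\ge2^{-2\chi n}$ and that the shift of $A$ occurs at $\PP(A)n/2$ or more times $i<n$.

Suppose that $T_m$ holds and $|F_{0,m}(0)-z|\le2^{-c_1m}$. For $i<n$, the point $F_{i,m}(0)$ lies in $F_{0,i}^{-1}(B(z,2^{-c_1m}))$. This is a $\cP_i$-measurable interval of length less than $\kappa$. So $F_{i,i+j}(0)$ is within $2\kappa$ of a $\cP_i$-measurable point. At a time when $A$ occurs, this has conditional probability at most $1-\kappa$. Choose such times successively, at least $j$ apart. There are at least $\PP(A)n/(2j)$ of them, and the estimate follows.

(b) The affine contractions $\psi_i$ of \eqref{dual} preserve a fixed interval, are $\cF_{i-1}$-measurable, and have exponent $\chi$. The quantity in question is $\psi_0\circ\dots\circ\psi_{-m+1}(0)$. Apply the same proof with time reversed.
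\end{proof}

\begin{rem}\label{degenerate}
By Lemmas \ref{entdim}(a) and \ref{spread}(a), $\delta=0$ if and only if $X_0$ is $\cP_0$-measurable.

Suppose that $\mu$ is a random Bernoulli measure, that $\delta>0$, and that $\beta_0$ is $\cF_0$-measurable. Two independent pasts then give functions $B_0$ which agree $\nu_\la$-almost everywhere, hence everywhere. So $B_0=\mathsf h_\la''/\mathsf h_\la'$ for a coordinate $\mathsf h_\la$ depending only on $\la$, and the maps $\mathsf h_\la\circ f_1\circ\mathsf h_{\theta\la}^{-1}$ are affine. For these measures, therefore, $\cS$ is non-linear unless a random analytic change of coordinates makes it self-similar.
\end{rem}

\section{Entropy of the projection when part of the digits are revealed.}\label{upper}

We use Hochman's inverse theorem in the following form.

\begin{thm}[{\cite[Theorem 2.7]{Ho}}]\label{inverse}
For all $\eps>0$ and $m_0\ge1$ there is $\kappa>0$ such that the following holds for large $m$. If $\eta,\zeta$ are probability measures on $[0,1]$ and $H(\eta*\zeta;m)<H(\zeta;m)+\kappa m$, then
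$$H(\eta;m)\le4\eps m+\#\{t<m:\ H(\zeta;t+m_0|t)\ge(1-2\eps)m_0\}.$$
\end{thm}

Indeed, by that theorem, at all but $\eps m$ scales either most components of $\zeta$ are $(\eps,m_0)$-uniform or most components of $\eta$ are $(\eps,m_0)$-atomic. The displayed bound follows by summing the component entropies of $\eta$.

Divide $\{1,\dots,L\}$ into intervals, called \textit{runs}, each declared \textit{hidden} or \textit{revealed}. Let $L'$ be the number of hidden positions. Let $\cR$ be generated by $\cP_0$ and the revealed digits.

\begin{prop}\label{H}
Suppose $\delta<1$. For every $\eps>0$ there is $n_0$ such that, if all runs have length at least $n_0$ and $L$ is large, then
$$H\big(t_L,\cD_{t_L}(X_0)\mid\cR\big)\le\delta\chi L'+\eps L .$$
\end{prop}

\begin{proof}
Take $\eps<(1-\delta)/4$. We choose in turn $m_0$, the constant $\kappa$ of Theorem \ref{inverse}, and integers $l$, $j$, $n_0$, each large in terms of the previous ones. Put $m=\lfloor\chi l\rfloor$. The symbol $o(\cdot)$ refers to $l\to\infty$. Let $a$ run over the multiples of $l$ in $[j,L-l]$; the remaining positions contribute a bounded amount.

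Let $\cT_a$ be the list of the $t_{a'}$ for the multiples $a'\le a$ of $l$, and let $\cT$ be the whole list. We have $H(t_{a+l}-t_a)=O(\log l)$ and $\EE|t_{a+l}-t_a-m|=o(l)$. So the chain rule and \eqref{total} give
\begin{equation}\label{sumA}
\sum_aA_a=(\delta\chi+o(1))L,\qquad A_a:=H\big(\cD_{t_a+m}(X_0)\mid\cD_{t_a}(X_0),\cT_a,\cP_0\big).
\end{equation}

Put $Y_a=F_{0,a}(0)$. Let $u_a$ be $2^{t_a}F_{0,a}'(0)$, rounded to a multiple of $2^{-m}$. Let $\phi_a=(F_{a-j,a}-F_{a-j,a}(0))/F_{a-j,a}'(0)$. Since $2^{-c_0j}\le2^{-m}$, \eqref{koebe} gives $F_{0,a}'=2^{-t_a}u_a\phi_a'\cdot(1+O(2^{-m}))$ on $I$. Hence
\begin{equation}\label{lin}
X_0=Y_a+2^{-t_a}u_a\phi_a(X_a)+O(2^{-t_a-m}).
\end{equation}

Let $\cA_a\subset\cP_a$ be generated by $\cP_0$, $\cT_a$, $\cD_{t_a}(Y_a)$, $u_a$ and $e_{a-j+1}^a$. Let $\eta_a$ be the law of $Y_a$ given $\cA_a$, and put $W_a=H(\eta_a;t_a+m)\le m$. Let $\hat\zeta_a$ be the law of $X_a$ given $\la$ and $e_{a-j+1}^a$. By martingale convergence we can take $j$ so large that, on dyadic intervals of length $2^{-m}$, the mean total variation distance between $\zeta_a$ and $\hat\zeta_a$ is at most $2^{-m}$. Given $\cA_a$, the pair $(Y_a,\cD_m(X_a))$ then has law $\eta_a\times\hat\zeta_a$ up to the same mean error. Writing $\xi_a$ for the image of $\hat\zeta_a$ under $2^{-t_a}u_a\phi_a$, we get from \eqref{lin}
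$$A_a\ge\EE\,H(\eta_a*\xi_a;t_a+m)-C .$$

Let $N_a$ be the number of $t<m$ with $H(\xi_a;t_a+t+m_0|t_a+t)\ge(1-2\eps)m_0$. By Lemma \ref{entdim} and bounded distortion, $\EE N_a\le\eps m$ and $\EE H(\xi_a;t_a+m)=\delta m+o(m)$. Convolution never decreases entropy by more than $O(1)$. So Theorem \ref{inverse}, after rescaling, yields
$$A_a\ge\delta m-o(m)+\kappa m\,\PP(W_a>5\eps m+N_a+C).$$
Comparing with \eqref{sumA} gives two conclusions. The average of $\EE W_a$ is at most $C\eps m$. And the sum of any $n$ of the $A_a$ is at most $\delta mn+o(1)L$.

Call $a$ \textit{inner} if $[a-j,a+j]$ lies in one revealed run, and let $\cU$ be the list of the $u_a$ for inner $a$. If $a$ and $a+l$ are inner in the same run, then $\cR$, $\cT$ and $u_a$ leave $O(1)$ choices for $u_{a+l}$. Hence $H(\cU\mid\cR,\cT)\le C(L/l+mL/n_0)$. The chain rule now bounds the entropy in the statement by
$$o(1)L+\sum_aH\big(\cD_{t_a+m}(X_0)\mid\cD_{t_a}(X_0),\cR,\cT,\cU\big).$$
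For inner $a$, the revealed digits determine $\phi_a$, and they determine $X_a$ up to $2^{-m}$. By \eqref{lin} the corresponding term is at most $\EE W_a+C$. There are at most $L'/l+CjL/n_0$ other terms, and each is at most $A_a$. The total is at most $\delta\chi L'+C\eps L$.
\end{proof}

\section{Recovering the hidden maps from the limit point.}\label{recover}

Let $L=N(k+2m)$. Cut $\{1,\dots,L\}$ into $N$ periods, each made of a \textit{zone} of length $k$ followed by two \textit{spacers} of length $m$. Some positions in the zones are hidden, and all other positions are revealed. Let $g_i$ be the composition over the $i$-th zone.

Let $\tilde e_1^L$ be a sequence defined on an extension of the probability space, and mark its compositions with a tilde. We call it a \textit{matched copy} if $(\la,\tilde e_1^L)$ has the same law as $(\la,e_1^L)$, the two sequences agree at the revealed positions, and
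\begin{equation}\label{match}
|F_{0,L}(0)-\tilde F_{0,L}(0)|\le2r(F_{0,L}),\qquad|\log r(F_{0,L})-\log r(\tilde F_{0,L})|\le1/L .
\end{equation}

\begin{prop}\label{S}
Suppose that $\cS$ is non-linear and $\delta>0$. For all $\eps>0$ and $B\ge1$ there is an integer $M$ such that the following holds for large $k$ and $m=Mk$. Let $1\le D\le2^{Bk}$, or let $\cS$ be projective and $D\ge1$ arbitrary. If $N$ is large, then every matched copy satisfies
$$\frac1N\sum_{i=1}^N\PP\big(\|g_i-\tilde g_i\|\ge2^{-D}\big)\le\eps .$$
\end{prop}

\begin{proof}
Consider a period whose first spacer is $(a,b]$, and put $F=F_{0,a}$, $\tilde F=\tilde F_{0,a}$ and $s=F_{a,b}$. Call the period \textit{active} if $\rho(F,\tilde F)\ge2^{-D-4\chi m}$. By Lemma \ref{pairs}(b),(c), if $\|g_i-\tilde g_i\|\ge2^{-D}$ then period $i$ or period $i-1$ is active, unless the two spacers of period $i-1$ contract by more than $2^{-3\chi m}$. That exception has probability $o(1)$ as $m\to\infty$. So it suffices to show that few periods are active. We may ignore those with $a>L-\sqrt L$.

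Consider an active period, and let $\Delta=\tilde F-F$ and $\cZ$ be as in Lemma \ref{pairs}. Put $d=C(2^{Bk}+m)$, so that $\#\cZ\le d$ in both cases of the statement. Let $\tilde G$ be the list of the hidden digits of $\tilde e$. We claim that one of the following holds:
\begin{enumerate}
\item[(P)] $s(0)$ is within $2^{-c_1m}$ of $\cZ$, a set determined by $\cP_a$ and $\tilde G$;
\item[(F)] $(s''/s')(X_b)$ is within $2^{-c_1m}$ of a number determined by $\cF_b$ and $\tilde G$.
\end{enumerate}

Assume that (P) fails. Put $x=F_{b,L}(0)$, $\tilde x=\tilde F_{b,L}(0)$, $y=s(x)$ and $\tilde y=s(\tilde x)$. The points $x$, $\tilde x$ and $X_b$ all lie in the image of $I$ under the second spacer, so they are within $2^{-c_0m}$ of each other. Also $|y-\tilde y|\le2^{-c_0m}|x-\tilde x|$ and $\dist(\tilde y,\cZ)\ge2^{-c_0m/4}$. If $M$ is large, Lemma \ref{pairs}(a) gives
$$|\Delta'(\tilde y)|\le2^{c_0m/2}|\Delta(\tilde y)|,\qquad|\Delta(\tilde y)|\ge\eta\,r(F),$$
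where $\eta>0$ does not depend on $N$. By \eqref{match}, $F(y)-F(\tilde y)=\Delta(\tilde y)+O(r(F)/L)$. For large $N$ it follows that
$$|\Delta(\tilde y)|\asymp r(F)|y-\tilde y|,\qquad|x-\tilde x|\ge c\eta .$$
Together with \eqref{koebe}, these estimates give
$$\tilde F'(\tilde y)/F'(y)=1+O\big(2^{-c_0m/2}|x-\tilde x|\big).$$
Now $F_{0,L}'(0)=F'(y)s'(x)F_{b,L}'(0)$, and likewise for the copy. The second condition in \eqref{match} therefore gives
$$\ln\Big|\frac{s'(x)}{s'(\tilde x)}\Big|=\ln\Big|\frac{\tilde F_{b,L}'(0)}{F_{b,L}'(0)}\Big|+O\big(2^{-c_0m/2}|x-\tilde x|+1/L\big).$$
Divide by $x-\tilde x$ and take $N$ large. We obtain
$$\frac{s''}{s'}(X_b)=\frac1{x-\tilde x}\ln\Big|\frac{\tilde F_{b,L}'(0)}{F_{b,L}'(0)}\Big|+O(2^{-c_0m/2}),$$
which is (F). The claim is proved.

Let $A$ be the event that the period is active, (P) holds, and the shift of $T_m$ to time $a$ occurs. If $\tilde G$ is replaced by a fixed list, then by Lemma \ref{spread}(a) the probability of $A$ given $\cP_a$ is at most $d2^{-cm}\le2^{-cm/2}$, for large $M$. The data processing inequality for relative entropy gives
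$$\tfrac12cm\,\PP(A)\le1+\mathrm I\big(e_{a+1}^b;\tilde G\mid\cP_a\big),$$
where $\mathrm I$ denotes mutual information. By the chain rule, the sum of these informations over all periods is at most $H(\tilde G\mid\la)\le NkH_1$.

The same argument applies to (F), using Lemma \ref{spread}(b), the informations $\mathrm I(e_{a+1}^b;\tilde G\mid\cF_b)$, and the chain rule in decreasing time. So the mean proportion of active periods is at most
$$4(1+kH_1)/(cm)+\PP(T_m^c)+\PP((T_m^*)^c)+o_N(1).$$
This is small when $M$ and $k$ are large.
\end{proof}

\section{Random Bernoulli measures for systems which are not projective.}\label{nonproj}

In this section $\mu$ is a random Bernoulli measure, $\cS$ is not projective, and $0<\delta\chi<h$. Our aim is to show that, once enough digits are revealed, different hidden maps are typically separated at a doubly exponential scale.

Put $\iota_j=-\log\PP(e_j\mid\la)$ and $\varpi(u)=\inf_{R>0}\big(Ru+\EE(\iota_1-R)_+\big)$. The function $\varpi$ is concave, tends to $0$ at $0$, and satisfies $\EE[\iota_j1_A]\le\varpi(\PP(A))$ for every event $A$. These facts hold for every $\mu$.

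A map $\gamma$ is \textit{$\eta$-small} if it is holomorphic on $\Om$, real on the real axis, and $|\gamma-\id|\le\eta$. Write $\gamma^s=s^{-1}\circ\gamma\circ s$. Let $\cB_\la$ be the countable set of $(\varrho/2)$-small maps $F^{-1}\circ\tilde F$, where $F,\tilde F$ are admissible compositions over a common interval $[-n,0]$. For an admissible past $\omega=(\omega_i)_{i\le0}$ with compositions $F_n$ over $[-n,0]$, put
$$\mathsf h_\omega=\lim_{n\to\infty}\frac{F_n-F_n(0)}{F_n'(0)},\qquad Y_\omega=1/\mathsf h_\omega' .$$
We regard $Y_\omega$ as the vector field $\partial_y$ in the coordinate $y=\mathsf h_\omega$. Its pull-back by a further admissible map is a multiple of the field of the extended past.

\begin{lem}\label{fields}
The following hold for almost every $\la$.

(a) For every admissible past $\omega$ there are $b_i\in\cB_\la$ and $\tau_i\to0$ with $(b_i-\id)/\tau_i\to Y_\omega$ uniformly on $\Om$.

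(b) A Lie algebra of smooth vector fields on $I$ which contains all the $Y_\omega$ and is closed under $C^3$ limits contains every smooth vector field.
\end{lem}

\begin{proof}
(a) Let $\Lambda_\eta$ be the set of $\la$ for which $\cB_\la$ contains an $\eta$-small map other than $\id$. For $F=F_{-n,0}$ put $t=\lfloor-\log r(F)\rfloor$. Normalized univalent maps form a compact family. So outside $\Lambda_\eta$, the pair $(t,\cD_t(F(0)))$ determines $F$ up to $C_\eta$ choices. By \eqref{total},
$$hn\le\delta\chi n+o(n)+n\,\varpi(\PP(\Lambda_\eta)).$$
Hence $\PP(\Lambda_\eta)$ is bounded below, and $\bigcap_\eta\Lambda_\eta$ has positive measure.

Take a typical $\la$ in this intersection, and $b=\id+v\in\cB_\la$ with $\|v\|=2^{-D}$, where $D$ is arbitrarily large. By Lemma \ref{zeros}, $v$ has $O(D)$ zeros near $I$. Since $\nu_\la$ has positive dimension, some admissible future has $X_0$ at distance at least $2^{-\sqrt D}$ from them, and also $r(F_{0,i})\ge2^{-2\chi i}$ for all $i\ge\sqrt D$. Let $D^{2/3}\le i\le D/(4\chi)$. Then $v=(1+o(1))v(X_0)$ on $F_{0,i}(\Om)$, so
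$$b^{F_{0,i}}=\id+(1+o(1))\,v(X_0)/F_{0,i}' ,$$
and the last term is $O(2^{-D/2})$.

Let $\Lambda'_\eta$ be the set of $\la$ for which $\cB_\la$ contains a map $\id+\tau(Y_{\omega'}+w)$ with $\omega'$ admissible, $0<|\tau|\le\eta$ and $|w|\le\eta$ on $\Om$. We have just found orbits, for a set of starting points of positive measure, which visit $\Lambda'_\eta$ with upper density $1$. By the ergodic theorem $\Lambda'_\eta$ has full measure for every $\eta$. Given $\omega$, take such a map at $\theta^{-n}\la$ and conjugate it by $F_n$. Letting $\eta\to0$ and then $n\to\infty$ proves (a).

(b) Let $\mathfrak v_\la$ be the Lie algebra generated by the $Y_\omega$. Pull-back by an admissible map embeds $\mathfrak v_\la$ in $\mathfrak v_{\theta\la}$, so its dimension $d\le\infty$ is almost surely constant. Choose measurably a subspace $V_\la\subset\mathfrak v_\la$ of dimension $\min\{d,4\}$. By recurrence there is $\ell$ such that, for infinitely many $n$, all $Z\in V_{\theta^{-n}\la}$ satisfy $\|Z\|\ge2^{-\ell}\sup_\Om|Z|$.

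Fix $\omega$, and non-zero $Z_n\in V_{\theta^{-n}\la}$ for these $n$. By Lemma \ref{zeros}, $Z_n$ is a polynomial of bounded degree times a function which is asymptotically constant on $F_n(\Om)$. So the normalized pull-backs $F_n^*Z_n\in\mathfrak v_\la$ have a subsequence converging to $Q(y)\partial_y$, where $y=\mathsf h_\omega$ and $Q\ne0$ is a polynomial.

Suppose $d\le3$. Then every element of $\mathfrak v_\la$ is such a pull-back for every $n$, so it is a polynomial field. Since $\partial_y\in\mathfrak v_\la$, this algebra consists of all polynomial fields of degree less than $d$. This holds for every $\omega$, so the coordinates $\mathsf h_\omega$ are M\"obius images of one another. But $\mathsf h_\omega\circ F$ is an affine image of the coordinate of the past extended by $F$. Hence $\cS$ is projective, which we excluded.

So $d\ge4$, and we can take $Z_n$ with a zero of order at least three at $F_n(0)$. Then $\deg Q\ge3$. The fields $\partial_y$ and $Q\partial_y$ generate all polynomial fields, and these are dense in $C^3$.
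\end{proof}

The next proposition says that no distribution of maps near the identity is almost invariant under conjugation.

\begin{prop}\label{N}
For almost every $\la$ there are $j_0\ge1$, a finite set $S$ of admissible compositions over $[-j_0,0]$, and $K,\eta,\kappa>0$ with the following property. Let $\ell\ge1$, and let $\gamma$ be a random $\eta$-small map taking finitely many values, all with $\|\gamma-\id\|\ge2^{-\ell}$. Then for some $s,\tilde s\in S$, the laws of $\gamma^s$ and $\gamma^{\tilde s}$ cannot be coupled within distance $2^{-K\ell}$ with probability at least $1-\kappa$.
\end{prop}

\begin{proof}
By Benyamini and Sternfeld \cite{BS}, the closed unit ball of an infinite dimensional real Hilbert space has a Lipschitz self-map $\Psi$ with $d_0:=\inf|\Psi(x)-x|>0$. Let $R\ge1$ be a Lipschitz constant for $\Psi$. Fix $\varsigma>0$ small in terms of $R$ and $d_0$. Let $a$ denote a random affine map $t\mapsto x+ut$, with $(x,u)$ uniform in $[-\frac14,\frac14]\times[\varsigma,2\varsigma]$.

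A \textit{chart} is an increasing $C^2$ diffeomorphism $\phi$ of $[-1,1]$ onto a subinterval of $(0,1)$. For a $(\varrho/2)$-small map $\gamma$ put $w(\gamma,\phi)=(1-2|\phi^{-1}\gamma\phi(0)|)_+$, with value $0$ when this is undefined. Define colours in the unit ball by
$$P_0=0,\qquad P_{J+1}(\gamma,\phi)=w(\gamma,\phi)\,\Psi\big(\EE_aP_J(\gamma,\phi\circ a)\big).$$
For $b\in\cB_\la$ we have $P_J(\gamma^b,\phi)=P_J(\gamma,b\circ\phi)$ whenever both sides are defined. We need three estimates. The constants $C_\phi$ depend only on $\varsigma$ and on bounds for $\phi'$.

\textit{Dependence on $\gamma$.} Induction on $J$ gives
\begin{equation}\label{c1}
|P_J(\gamma,\phi)-P_J(\tilde\gamma,\phi)|\le C_\phi(R/\varsigma)^J\|\gamma-\tilde\gamma\|.
\end{equation}

\textit{Dependence on $\phi$.} Suppose $\max\phi'/\min\phi'\le Q$. Suppose $\tilde\phi=\phi\circ g$ on $[-\frac34,\frac34]$, where $\|g-\id\|_{C^2}\le\eps$ and $\eps$ is small in terms of $Q$. Then, for all $J$ and $\gamma$,
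\begin{equation}\label{c2}
|P_J(\gamma,\phi)-P_J(\gamma,\tilde\phi)|\le C_Q\,\eps .
\end{equation}
Indeed, the two values of $w$ differ by $O(Q\eps)$. Let $\tilde a(t)=g(x)+g'(x)ut$. The laws of $a$ and $\tilde a$ differ by $O(\eps)$ in total variation. Also $\tilde\phi a=(\phi\tilde a)g_a$, where $g_a=\tilde a^{-1}ga$ is within $4\varsigma\eps$ of $\id$ in $C^2$. So the bound for $J$ gives the bound $O(Q\eps)+R(O(\eps)+4\varsigma C_Q\eps)$ for $J+1$. As $8\varsigma R\le1$, the induction closes for large $C_Q$.

\textit{Dependence on $J$.} If $\|\gamma-\id\|\ge2^{-\ell}$, then
\begin{equation}\label{c3}
|P_{J+1}(\gamma,\phi)-P_J(\gamma,\phi)|\le C_\phi\,\ell/J .
\end{equation}
We may assume that $J/\ell$ is large. Let $\phi_j=\phi a_1\cdots a_j$ with independent $a_i$, and let $x_j=\phi_j(0)$. For $j\ge1$ the point $x_j$ has density at most $C_\phi$. Let $N_j$ count the zeros of $\gamma-\id$ in $\Om_{\varrho/2}$ which lie within $C_\phi(2\varsigma)^j$ of $x_{\min\{j,J\}}$. By Lemma \ref{zeros}, $\EE N_j\le C_\phi\ell(2\varsigma)^j$.

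If $w(\gamma,\phi_J)>0$, then $|\gamma(x_J)-x_J|\le C_\phi(2\varsigma)^J$. Lemma \ref{zeros} then gives $\sum_{j\ge0}N_j\ge J-C_\phi\ell\ge J/2$, so $N_j\ge J2^{-j-2}$ for some $j$. This last event is determined at depth $\min\{j,J\}$. Iterate the recursion, stopping when one of these events is seen and bounding the difference of colours there by $2$. Paths which are not stopped contribute nothing. So the left side of \eqref{c3} is at most
$$2\sum_{j\ge0}R^j\,\PP(N_j\ge J2^{-j-2})\le C_\phi\frac\ell J\sum_{j\ge0}(4\varsigma R)^j ,$$
which proves \eqref{c3}.

Now suppose the proposition fails for some $\la$ as in Lemma \ref{fields}. Choose finite sets $S_i$ of admissible compositions over $[-i,0]$ such that each $b\in\cB_\la$ equals $s^{-1}\tilde s$ with $s,\tilde s\in S_i$ for all large $i$. This is possible because a common prefix does not change $b$. By Lemma \ref{zeros} there is an integer $C_i$ such that conjugation by $S_i$ replaces the lower bound $2^{-\ell}$ by $2^{-C_i\ell}$.

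Take counterexamples $\gamma_i,\ell_i$ for $S_i$, with $\kappa=1/i$, $K=i^2C_i$, and $\eta$ so small that all the conjugates are $(1/i)$-small. Fix $s_i\in S_i$, and put $\Gamma_i=\gamma_i^{s_i}$ and $J_i=\lceil iC_i\ell_i\rceil$. By \eqref{c2}, after passing to a subsequence, the limit
$$\alpha(\phi,\tilde\phi)=\lim_i\EE\big\langle P_{J_i}(\Gamma_i,\phi),P_{J_i}(\Gamma_i,\tilde\phi)\big\rangle$$
exists for all pairs of charts and is continuous in the $C^2$ topology. By \eqref{c1} and the assumed couplings, the limit is unchanged if $s_i$ is replaced by any other element of $S_i$. Since $\gamma^{\tilde s}=(\gamma^s)^b$ for $b=s^{-1}\tilde s$, we get $\alpha(b\phi,b\tilde\phi)=\alpha(\phi,\tilde\phi)$ for all $b\in\cB_\la$.

Suppose that maps $b_i$ preserve $\alpha$ and $(b_i-\id)/\tau_i\to Y$ in $C^3$, with $\tau_i\to0$. Their iterates approximate the local flow of $Y$ in $C^2$, so this flow preserves $\alpha$. Applying this to products and commutators of flows, we see that the fields whose flows preserve $\alpha$ form a Lie algebra closed under $C^3$ limits. By Lemma \ref{fields} it contains every smooth field. Fields which are affine near one interval and vanish near another move two disjoint affine charts independently. As $\alpha$ is symmetric, it takes a single value on all pairs of affine charts with disjoint images.

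Fix an affine chart $\phi$, and put
$$Z=\EE_aP_{J_i}(\Gamma_i,\phi a),\qquad Z_a=\EE_{a'}P_{J_i}(\Gamma_i,\phi aa').$$
Expand $|Z_a-Z|^2$ into averages of inner products. In each of them the two charts have disjoint images with probability at least $1-16\varsigma$. Hence $\limsup_i\EE\,\EE_a|Z_a-Z|^2\le128\varsigma$. On the other hand $w(\Gamma_i,\phi a)\to1$ uniformly, so \eqref{c3} gives $Z=\EE_a\Psi(Z_a)+o(1)$. Therefore
$$d_0\le\limsup_i\EE|Z-\Psi(Z)|\le R\sqrt{128\varsigma},$$
which is false for small $\varsigma$.
\end{proof}

Consider now a zone $(0,k]$ made of $q$ hidden blocks of length $n$, each followed by a revealed \textit{inner spacer} of length $n'$. Thus $k=q(n+n')$. Let $\cK$ record, at the end $a$ of each inner spacer, the sign of $F_{0,a}'(0)$ and the integer $\lfloor\eta_1^{-1}\log r(F_{0,a})\rfloor$. Here $\eta_1>0$ is a small constant, fixed in the next proof. Then $H(\cK\mid\la)=O(q\log(n+n'))$.

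\begin{prop}\label{I}
For every $\eps>0$ there are $M'$ and $B$ such that the following holds for large $n$, for $n'=M'n$, for every $D\ge1$, and for all $q\ge q(n,D)$. Suppose $(\la,\tilde e_1^k)$ has the same law as $(\la,e_1^k)$, with the same inner spacers and the same $\cK$. Then, with probability at least $1-\eps$, either $\|F_{0,k}-\tilde F_{0,k}\|\ge2^{-2^{Bk}}$, or the two maps of a hidden block are at distance $2^{-D}$ or more for at most $\eps q$ blocks.
\end{prop}

\begin{proof}
The property in Proposition \ref{N} is a co-analytic condition on the finite tuple of maps $S$, so it is measurable in $\la$. Hence on a set $\Lambda_0$ of positive measure it holds with the same $j_0,K,\eta,\kappa$ and the same set $S$ of words. We may also assume that the probabilities and the contraction ratios of these words are bounded below on $\Lambda_0$.

\textit{Conditioning.} Let $j_1$ be a large constant. Using only $\la$, select in each inner spacer a maximal family of disjoint windows $(b-j_0,b]$ with $\theta^b\la\in\Lambda_0$, at distance at least $j_1$ from both ends of the spacer. Call a window \textit{free} if its word is in $S$. Condition on $\la$, on the set of free windows, and on all digits outside them. The words in the free windows are then independent, and each element of $S$ has probability bounded below.

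An inner spacer is \textit{good} if it has at least $cn'$ free windows and its ratio $r$ is at least $2^{-Cn'}$ for all choices of the free words. For suitable $c,C$ this has probability tending to $1$ as $n\to\infty$. By Markov's inequality, with constants now depending on $\eps$, the following hold with probability at least $1-\eps/2$.
\begin{itemize}
\item At most $\eps q/4$ inner spacers are not good.
\item The list $\tilde G$ of hidden digits of $\tilde e$ belongs to a set of at most $2^{Cnq}$ lists determined by $\la$.
\item Both words have ratio at least $2^{-Ck}$ over the zone, for all choices of the free words.
\end{itemize}
Fix such a conditioning and such a list $\tilde G$, with more than $\eps q$ blocks at distance $2^{-D}$ or more. Let $A$ be the event that the two words have the same $\cK$ and $\|F_{0,k}-\tilde F_{0,k}\|<2^{-2^{Bk}}$. We will show that
\begin{equation}\label{coll}
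\PP(A)\le2^q(1-\kappa')^{cn'\eps q/4},
\end{equation}
with $\kappa'>0$ independent of $n$. For large $M'$, summing over $\tilde G$ then proves the proposition.

\textit{States.} Let $a$ be an endpoint of a free window, and put $F=F_{0,a}$ and $\tilde F=\tilde F_{0,a}$. These maps end with $j_1$ common letters, so $\tilde F'/F'$ is constant on $\Om$ up to a factor $1+O(2^{-c_0j_1})$. On $A$ this ratio is $1+O(\eta_1)$ at one point. Moreover $F(x)-\tilde F(\tilde x)=o(r(F))$ for two points $x,\tilde x$ in the image of the rest of the spacer, which has length at most $2^{-c_0j_1}$. For suitable $\eta_1$ and $j_1$, the \textit{state} $\gamma=F^{-1}\tilde F$ is therefore $\eta$-small on $A$.

By Lemma \ref{pairs}(c), each distant block has $\rho\ge c2^{-D}$ at one of its two ends. Mark the inner spacer adjacent to that end. At least $\eps q/4$ spacers are both marked and good. By Lemma \ref{pairs}(b), all states in these spacers satisfy $\|\gamma-\id\|\ge2^{-D'}$, with $D'=Cn'D$. There are at most $2^q$ possibilities for this set of spacers. Fix one, and call its members \textit{active}.

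The states form a Markov chain. Across a free window, $\gamma$ moves to $\gamma^s$ with $s$ random. Between two free windows it moves to $g^{-1}\gamma\tilde g$, where $g,\tilde g$ are fixed. Kill the chain when the state is not $\eta$-small, or when $\|\gamma-\id\|<2^{-D'}$ in an active spacer.

\textit{Norms.} There are at most $2^{Ck}$ possible states. Join two states when their distance is at most $2^{-\ell}$, and call the connected components \textit{$\ell$-classes}. For $\ell\ge Ck$ these have diameter at most $2^{-\ell/2}$. For a measure $\pi$ on the states put $\|\pi\|_\ell^2=\sum_U\pi(U)^2$, summed over the $\ell$-classes $U$. We start with $\pi=\delta_{\id}$ and $\ell=Ck$, taking $q$ so large that $\ell\ge4KD'$.

By Lemma \ref{zeros}, a step $\gamma\mapsto g^{-1}\gamma\tilde g$ sends different $\ell$-classes into different $\ell^+$-classes, where $\ell^+=C\ell\log(2/r(\tilde g))$. So the new distribution satisfies $\|\pi^+\|_{\ell^+}\le\|\pi\|_\ell$. By the triangle inequality the same holds across a free window, with $\ell^+=C\ell$. We claim that across a free window in an active spacer
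\begin{equation}\label{gap}
\|\pi^+\|_{\ell^+}\le(1-\kappa')\|\pi\|_\ell .
\end{equation}

Suppose not, and normalize $\|\pi\|_\ell=1$. Write $\pi^+=\sum_sp_s\pi_s$, where $\pi_s$ is the surviving image of $\pi$ under $\gamma\mapsto\gamma^s$. Each $\pi_s$ has norm at most $1$. By uniform convexity, as $\kappa'\to0$, all of them have norm $1-o(1)$ and mutual distances $o(1)$. Choose a point $\gamma_U$ of the support of $\pi$ in each charged class $U$, and let $\gamma$ equal $\gamma_U$ with probability $\pi(U)^2$.

A class $U'$ charged by $\pi_s$ comes from a single $U$, and it lies within $C2^{-\ell/2}$ of $\gamma_U^s$. The sum of $\pi_s(U')^2$ over the classes coming from $U$ is at most $\pi(U)^2$. So, up to mass $o(1)$, the law of $\gamma^s$ can be coupled within distance $C2^{-\ell/2}$ with the measure $U'\mapsto\pi_s(U')^2$. For different $s$ these measures differ by $o(1)$ in total variation. This contradicts Proposition \ref{N}, applied with $\ell/(4K)$ in place of $\ell$. So \eqref{gap} holds.

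At the last free window, the norm is thus at most $(1-\kappa')^{cn'\eps q/4}$. The level is at most $2^{Ck}$, since there are at most $2k$ steps and the product of the ratios $r(\tilde g)$ is at least $2^{-Ck}$. Let $g,\tilde g$ be the remaining compositions. On $A$ the last state satisfies $\|g-\gamma\tilde g\|\le2^{Ck-2^{Bk}}$. If $B$ is large, Lemma \ref{zeros} puts all such states in one class. Its mass is at most the norm, and \eqref{coll} follows.
\end{proof}

\section{The dimension formula for random projections of measures.}

We can now prove the main result.

\begin{thm}\label{main}
Let $\cS$ be a random countable analytic IFS, and let $\mu$ be an ergodic measure with $H(e_1\mid\la)<\infty$ and $\chi<\infty$. Suppose that $\cS$ is non-linear for $\mu$ and that $X_0$ is not $\cP_0$-measurable. Assume one of the following:
\begin{enumerate}[(i)]
\item $\cS$ is projective, for instance all its maps are M\"obius;
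\item there is $B$ such that, for infinitely many $n$ and almost every $\la$, any two distinct admissible maps $F,\tilde F$ over $[0,n]$ satisfy $\|F-\tilde F\|\ge2^{-2^{Bn}}$;
\item $\mu$ is a random Bernoulli measure.
\end{enumerate}
Then $h_\mu(\cS)=\min\{\chi,h\}$. Equivalently, for almost every $\la$,
$$\dim\nu_\la=\min\{1,h/\chi\}.$$
\end{thm}

\begin{proof}
We know that $0<\delta\le\min\{1,h/\chi\}$. Suppose that $\delta<1$ and $\delta\chi<h$. Fix $\eps>0$, and let $n$ be large; in case (ii) take it from the given sequence.

Choose a finite set of words of length $n$ with probability at least $1-\eps$. Then choose $D$ so that, for all $\la$ outside a set of measure $\eps$, the maps of any two of these words are equal or at distance at least $2^{-D}$. In case (ii) simply take $D=2^{Bn}$.

In cases (i) and (ii), let each zone be one hidden block of length $k=n$, and let $\cK$ be trivial. In the remaining case, let each zone be as in Proposition \ref{I}, and let $\cK$ collect the corresponding data of all zones. Add spacers as in Proposition \ref{S}, and take $N$ periods. All runs have length at least $n$. The proportion $L'/L$ of hidden positions is bounded below by a constant which depends on $\eps$ but not on $n$.

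Let $\cJ$ consist of $\cD_{t_L}(F_{0,L}(0))$ and $\lfloor-L\log r(F_{0,L})\rfloor$. Let $\tilde e_1^L$ be a conditionally independent copy of $e_1^L$ given $\cR$, $\cJ$ and $\cK$. It is a matched copy. In cases (i) and (ii) we apply Proposition \ref{S} with the above $D$. In the remaining case we apply it with $2^{Bk}$ in place of $D$, and then apply Proposition \ref{I} to each zone. Either way, the mean probability that the two maps of a hidden block differ is at most $6\eps$.

Let $\Phi$ be the list of the maps of the hidden blocks. If $g$ is one of them and $A=\{g\ne\tilde g\}$, then
$$H(g\mid\cR,\cJ,\cK)\le H(g\mid\tilde g,\la)\le1+n\,\varpi(\PP(A)).$$
Since $\varpi$ is concave, $H(\Phi\mid\cR,\cJ,\cK)\le(\varpi(6\eps)+1/n)L'$. Below, $o(1)$ refers to $n\to\infty$, with $N$ large in terms of $n$. Proposition \ref{H} gives $H(\cJ\mid\cR)\le\delta\chi L'+o(1)L$, and we have $H(\cK\mid\la)=o(1)L$. Hence
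\begin{equation}\label{up}
H(\Phi\mid\cR)\le(\delta\chi+\varpi(6\eps))L'+o(1)L .
\end{equation}

On the other hand $H(e_1^L\mid\cP_0)=\bar hL$, while the revealed runs have entropy at most $\bar h(L-L')+o(1)L$. So the hidden digits have entropy at least $\bar hL'-o(1)L$ given $\cR$. Given $\la$ and its map, each hidden word has entropy
$$H(e_1^n\mid\la)-H(F_{0,n}\mid\la)\le(\bar h-h+o(1))n.$$
Therefore $H(\Phi\mid\cR)\ge hL'-o(1)L$. Comparing with \eqref{up} and letting $n\to\infty$, we get $h\le\delta\chi+\varpi(6\eps)$. For small $\eps$ this is a contradiction.
\end{proof}

\begin{cor}\label{eoc}
Under the hypotheses of Theorem \ref{main}, if there are no exact overlaps, then the Hausdorff and packing dimensions of $\nu_\la$ equal $\min\{1,\bar h/\chi\}$ for almost every $\la$.
\end{cor}

\section{Examples of random systems with overlaps.}\label{classes}

\noindent\textbf{7.1. Random self-similar systems of Kahane--Salem type.}

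\medskip

We first show that non-linearity cannot be omitted. Let $\Lambda=\Z_2$ be the group of $2$-adic integers, with Haar measure and $\theta\la=\la+1$. Let $E=\{0,1\}$, with fair independent digits, and let $\varphi_e^\la(x)=(x+e\,t(\la))/4$. Then $\bar h/\chi=1/2$, and $\nu_\la$ is an infinite convolution of two-point measures, as in \cite{KS}.

\begin{prop}\label{counter}
For every $\eps>0$ there is a continuous function $t:\Lambda\to(0,1)$ such that, for every $\la$, there are no exact overlaps and the limit set has upper box dimension less than $\eps$.
\end{prop}

\begin{proof}
Let $u_j(\la)$ be the least $u\ge1$ such that $2^j$ divides $\la+u$. Put
$$t=\sum_{j\ge j_0}t^{(j)},\qquad t^{(j)}=2^{\,u_j\bmod j}\,4^{-u_j-4^j}.$$
The contribution of $t^{(j)}$ to $X_0=\sum_i4^{-i}e_it(\la+i-1)$ has the form $\sum_vk_{j,v}4^{-v-1-4^j}$. Here $v$ runs over the positive integers such that $2^j$ divides $\la+v$, and the $k_{j,v}$ are integers in $[0,4^j]$. Up to an error $O(4^{-N})$, only the terms with $v\le N$ and $4^j\le2N$ matter. Their sum takes at most $\prod_j(4^j+1)^{N2^{-j}+1}$ values. So the upper box dimension is at most $\sum_{j\ge j_0}(j+1)2^{-j}$, which is less than $\eps$ for large $j_0$.

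Now let $(c_i)\in\{-1,0,1\}^n$ be non-zero, and put $\Sigma_j=\sum_ic_i4^{-i}t^{(j)}(\la+i-1)$. For $j\ge n$ at most two values of $v$ occur in this sum, and for each of them the exponents $u_j\bmod j$ are distinct. The two values differ by $2^j$, so $\Sigma_j\ne0$. Moreover $\Sigma_j$ is an integer multiple of $4^{-4^j-2^j-n}$, and $|\Sigma_j|\le n2^j4^{-4^j}$. For large $J$ the tail $\sum_{j>J}\Sigma_j$ is therefore non-zero and smaller than $4^{-4^J-2^J-n}$, while the preceding partial sum is a multiple of this number. Hence $\sum_j\Sigma_j\ne0$, and different words give different maps.
\end{proof}

\noindent\textbf{7.2. Continued fractions with stationary partial quotients.}

\medskip

Let $\varphi_e^\la(x)=1/(a_e(\la)+x)$, where the real numbers $a_e(\la)$ are at least some $a_*>1$. Put $a_i=a_{e_i}(\theta^{i-1}\la)$. Then $X_0$ is the continued fraction $[a_1,a_2,\dots]$. Overlaps occur when two values of a partial quotient are close; compare \cite{Ly,SSU,MU}.

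\begin{cor}\label{cf}
Let $\mu$ be ergodic, with $H(e_1\mid\la)<\infty$ and $\EE\log a_1<\infty$. Suppose that $a_1$ is not a function of $\la$ and the digits $e_i$, $i\ne1$. Then, given $\la$, the law of $[a_1,a_2,\dots]$ has dimension $\min\{1,h/\chi\}$.
\end{cor}

\begin{proof}
Since $a_1=1/X_0-X_1$, the point $X_0$ is not $\cP_0$-measurable. Next, $\beta_b=-2/(X_b+q_b)$, where $q_b=a_b+1/q_{b-1}$ is $\cP_b$-measurable. If $\beta_1$ were $\cF_1$-measurable, so would be $q_1$, and $a_1=q_1-1/q_0$ would be determined by $\la$ and the other digits. So Theorem \ref{main}(i) applies.
\end{proof}

For instance, let $a_i=A+\cos2\pi(\la+i\alpha)+te_i$, with $A>2$, $t>0$ and $\alpha$ irrational, and let $e_i\in\{0,1\}$ be independent fair digits. Suppose two words give the same map for a set of $\la$ of positive measure. By analyticity they do so for all complex $\la$. As $\mathrm{Im}\,\la\to\infty$ all the $a_i$ tend to infinity, and we find successively that the digits agree. So there are no exact overlaps, and the dimension is $\min\{1,1/\chi\}$ for \textit{every} $A$, $t$ and $\alpha$, and almost every $\la$.

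\medskip
\noindent\textbf{7.3. Analytic systems and arbitrary invariant measures.}

\medskip

Condition (ii) of Theorem \ref{main} holds for all exponentially separated systems, so the theorem extends the result of \cite{Ra} to ergodic measures for which the system is non-linear and $\delta>0$. It also holds for every finite system of rational functions with rational coefficients. Indeed, a non-zero difference $F-\tilde F$ of compositions of length $n$ has degree at most $C^n$. So it is non-zero at a rational point of $I$ with denominator at most $C_1^n$, and its value there is a rational number with denominator at most $2^{C_2^n}$.

Here is a class in which no hypothesis on the measure has to be checked. The condition is a random form of the separation of the dual system used in \cite{BKT}.

\begin{cor}
Let $E$ be finite, and let the ratios $r(\varphi_e^\la)$ be bounded below. Put $\mathsf N_e^\la=(\varphi_e^\la)''/(\varphi_e^\la)'$ and $M=\sup_{e,\la}\|\mathsf N_e^\la\|$. Suppose that
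$$\inf_{\la,\ e\ne\tilde e}\ \min_I|\mathsf N_e^\la-\mathsf N_{\tilde e}^\la|>2M/(2^{c_0}-1).$$
Then, for every ergodic measure $\mu$, the dimension of $\nu_\la$ is $0$ or $\min\{1,\bar h/\chi\}$.
\end{cor}

\begin{proof}
All values of $F''/F'$ on $I$ have modulus at most $M/(1-2^{-c_0})$. By \eqref{dual}, the values $\beta_0$ and $X_0$, together with $\la$, determine $e_0$. So $\cS$ is non-linear whenever $\bar h>0$. The same recursion, applied at the last position where two words of length $n$ differ, shows that their values of $F''/F'$ at $0$ differ by at least $2^{-Cn}$. By Cauchy's estimates and the two-constants theorem, $\|F-\tilde F\|\ge2^{-C'n}$. So there are no exact overlaps, and Theorem \ref{main}(ii) applies.
\end{proof}

Finally, by Remark \ref{degenerate}, Theorem \ref{main}(iii) covers every product measure with $\delta>0$, finite entropy and finite exponent, on any random countable analytic system which is not conjugate to a self-similar one. When $\Lambda$ is a point and $E$ is finite, the excluded self-similar case is the theorem of \cite{KK,O1}. Proposition \ref{counter} shows that over a general environment it has to be excluded.

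\end{document}
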